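# Sketching Earth Mover Distance to within 1+ε in Subpolynomial Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a linear sketch of size $2^{\tilde O(\log^{3/4}\Delta)}=\Delta^{o(1)}$ that approximates Earth Mover Distance on the grid $[\Delta]^d$ within a factor $1+\varepsilon$, for every fixed $d$ and $\varepsilon$. This yields a one-pass turnstile streaming algorithm. In the plane, the best previous sketch needed space $\Delta^{\delta}$ for an $O(1/\delta)$-approximation. With $O(\log\Delta)$ passes, our space bound improves to $2^{\tilde O(\sqrt{\log\Delta})}$.

## 1. Introduction

Fix a dimension $d$ and a norm on $\mathbb R^d$. Let $X=\{0,\dots,\Delta-1\}^d$ with $\Delta=2^L$. For $\mu\in\mathbb R^X$ with $\sum_x\mu(x)=0$, let $\mathrm{EMD}(\mu)$ be the minimum cost of transporting the positive part of $\mu$ to its negative part. When $\mu$ counts red points minus blue points, this is the cost of a cheapest red–blue perfect matching. In a turnstile stream, points of both colours are inserted and deleted in any order.

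Estimating planar EMD in this model is Question 7 on the 2006 list of open problems in data streams [McG06]. To our knowledge, the best previous results are the following.

- Embedding into $\ell_1$ gives an $O(\log\Delta)$-approximation in polylogarithmic space [Cha02, IT03, Ind04]. This distortion is optimal for such embeddings [GO26]; see also [NS07, GORY26].
- Andoni, Do Ba, Indyk and Woodruff [ADIW09] give an $O(1/\delta)$-approximation in space $\Delta^\delta$.
- Constant-size sketches cannot achieve a constant approximation [AKR15].

Andoni, Nikolov, Onak and Yaroslavtsev [ANOY14] obtained a $(1+\varepsilon)$-approximation for $n$ points with space $n^\delta$ in the massively parallel and streaming-with-sorting models. Both models keep the whole input available. They asked for an efficient algorithm in the ordinary streaming model, and raised the possibility that EMD separates the parallel model from linear sketching.

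No constant approximation in space $\Delta^{o(1)}$ was known, and no $(1+\varepsilon)$-approximation in space $\Delta^\delta$ for small $\delta$. We obtain both at once.

**Theorem 1.** For every $\varepsilon\in(0,1)$ there is a random linear map $\mathbb R^X\to\mathbb R^k$, with
$$k=\exp\!\big(O(\varepsilon^{-1-d/4}\,L^{3/4}\log^{9/4}L)\big),$$
such that for each $\mu$ one can compute $(1\pm\varepsilon)\mathrm{EMD}(\mu)$ from the image of $\mu$ with probability at least $0.9$. For streams holding at most $n$ points at a time, this gives a one-pass turnstile algorithm storing $O(k\log n)$ bits, including its randomness.

**Theorem 2.** With $L+1$ passes, the same guarantee holds in space
$$\exp\!\big(O(\varepsilon^{-2-d/2}\sqrt L\,\log^{9/2}L)\big)\cdot\log n .$$

For fixed $\varepsilon$ and $\Delta=n^{O(1)}$, both bounds are $n^{o(1)}$. Decoding takes $k^{O(1)}$ real-arithmetic operations. We have not optimized the update time, which is $\Delta^{O(1)}$. Whether polylogarithmic space suffices remains open.

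### Method

We solve the transport problem by an iteration in which each dyadic cube repeatedly takes a few random samples. If there are $R$ rounds, the output depends on only $2^{\tilde O(R)}$ cubes. The goal is therefore to make $R$ polynomially smaller than $L$.

Preconditioned first-order methods [She17, KNP19] need a number of iterations at least proportional to the distortion of an $\ell_1$ embedding, which is $\Omega(L)$. We reach $R=\tilde O(\sqrt L)$ with a preconditioner adapted to the current flow. Its analysis has two parts.

- A maximal inequality, valid for an arbitrary weight, controls all $L$ scales at polylogarithmic cost in $L$ (Section 3).
- The weight induced by any flow dominates some nearly optimal flow (Section 4).

Section 5 gives the iteration. Section 6 simulates any $R$ adaptive rounds by one non-adaptive linear sketch of size $2^{\tilde O(\sqrt{RL})}$.

Several ingredients are classical. The preconditioner is a multilevel Gauss–Seidel sweep, and Lemma 5(a) is its standard energy estimate (cf. [XZ02]). Section 4 uses Lipschitz truncation [AF84]. Lazy evaluation of a local iteration goes back to [PR07] and is used for multistage optimization in [ZJ25]. Section 6 builds on precision sampling [AKO11, And17].

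## 2. Cubes, flows and atoms

Scale the norm so that $|z|_\infty\le\|z\|\le C_0|z|_\infty$. The symbols $O(\cdot)$ and $\lesssim$ hide constants depending only on $d$ and the norm. We may assume that $L$ is large and $\varepsilon\ge1/L$, since otherwise the stated bounds allow us to store $\mu$. We also assume that $\varepsilon$ is below a small constant, and prove accuracy $1\pm O(\varepsilon)$. Put $\kappa=16(C_0+1)/\varepsilon=O(L)$.

### The graph

Let $V$ be the set of dyadic cubes of $X$. A cube $Q$ has level $\ell(Q)\in\{0,\dots,L\}$, side $h_Q=2^{\ell(Q)}$ and lowest corner $z_Q$. We identify points with cubes of level $0$. The metric
$$\operatorname{dist}(P,Q)=\|z_P-z_Q\|+|h_P-h_Q|$$
on $V$ extends the metric on $X$.

Join distinct $P,Q$ by an edge if $\operatorname{dist}(P,Q)\le\kappa\min(h_P,h_Q)$. Orient edges from the smaller cube to the larger, breaking ties arbitrarily. Let $E$ be the set of edges, and $E(x)$ the set of edges with an end containing the point $x$. Then $|E(x)|\le L^{O(1)}$. For $u:V\to\mathbb R$ and $e=(P,Q)$, write
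$$\partial_eu=\frac{u(P)-u(Q)}{\operatorname{dist}(P,Q)}.$$

**Lemma 3.** Let $V'\subseteq V$ be closed under taking ancestors. If $|\partial_eu|\le b$ for all edges inside $V'$, then $u$ is $(1+\varepsilon)b$-Lipschitz on $V'$.

*Proof.* Let $P,Q\in V'$ be at distance $r$. Move from each to its first ancestor (possibly itself) of side at least $2r/\kappa$. A step from a cube of side $h$ to its parent is an edge of length at most $(C_0+1)h$. So each ascent has length at most $4(C_0+1)r/\kappa=\varepsilon r/4$. The two ancestors are at distance at most $r+\varepsilon r/2\le 2r$, so they are equal or adjacent. The resulting path has length at most $(1+\varepsilon)r$. ∎

A *flow* is a vector $f\in\mathbb R^E$. Its *cost* is $\|f\|_1$. Define the seminorm
$$\|f\|_*=\max\{\langle f,\partial u\rangle: u\text{ is 1-Lipschitz on }V\}\le\|f\|_1 .$$

### Atoms

For $h=2^j$ and $z\in\{0,h,\dots,\Delta-h\}$, take the function on $[0,\Delta]$ that equals $\cos^2(\pi(t-z)/2h)$ for $|t-z|\le h$ and is zero elsewhere. For the last node $z=\Delta-h$, redefine it to be $1$ on $[z,\Delta]$.

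Tensor products give a partition of unity $\{\chi_P:\ell(P)=j\}$ on $[0,\Delta]^d$ with $\chi_P(z_P)=1$. The gradient of $\chi_P$ has size $O(1/h)$ and is $O(1/h^2)$-Lipschitz.

An *atom* is a pair $\alpha=(P,Q)$ with $\ell(Q)=\ell(P)+1$ and $\chi_P\chi_Q\not\equiv0$. Atoms are edges, and we denote their set by $A$. An atom inherits its level $\ell(\alpha)$, side $h_\alpha$ and corner $z_\alpha$ from $P$. Put
$$\psi_\alpha=\operatorname{dist}(P,Q)\,\chi_P\chi_Q .$$
This function is supported within $\ell_\infty$-distance $h_\alpha$ of $z_\alpha$. It satisfies $|\psi_\alpha|\lesssim h_\alpha$ and $|\nabla\psi_\alpha|\lesssim1$, and $\nabla\psi_\alpha$ is $O(1/h_\alpha)$-Lipschitz.

Each point lies in $O(1)$ supports per level. Two atoms *overlap* if their supports meet. An atom overlaps $O(1)$ atoms of each higher level.

For $u:V\to\mathbb R$, let $U_j=\sum_{\ell(P)=j}u(P)\chi_P$. Then $u(P)=U_{\ell(P)}(z_P)$, and $U_j-U_{j+1}=\sum_{P,Q}(u(P)-u(Q))\chi_P\chi_Q$ with $P,Q$ ranging over levels $j$ and $j+1$. Therefore
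$$U_j=u(X)+\sum_{\ell(\alpha)\ge j}(\partial_\alpha u)\,\psi_\alpha. \tag{1}$$

For $c\in\mathbb R^A$ define
$$u_c(P)=\sum_{\ell(\alpha)\ge\ell(P)}c_\alpha\psi_\alpha(z_P),\qquad Hc=\partial u_c\in\mathbb R^E .$$
By (1), $\partial u=H\,\partial_Au$, where $\partial_Au$ is the restriction of $\partial u$ to $A$.

**Lemma 4.** Let $f^0_\alpha=\sum_x\mu(x)\psi_\alpha(x)$ for $\alpha\in A$, and $f^0=0$ off $A$. Then $\|f^0\|_*=\mathrm{EMD}(\mu)$ and $\|f^0\|_1\lesssim L\cdot\mathrm{EMD}(\mu)$.

*Proof.* By (1), $\langle f^0,\partial u\rangle=\sum_x\mu(x)u(x)$. Lipschitz functions extend from $X$ to $V$ with the same constant, so Kantorovich duality gives the first claim. For the second, sum $\sum_\alpha|\psi_\alpha(x)-\psi_\alpha(x')|\lesssim L\|x-x'\|$ over an optimal transport plan. ∎

### Nearness

A cube $Q$ is *near* a point $x$ if $|z_Q-z_P|_\infty\le5\kappa h_Q$, where $P$ is the cube of level $\ell(Q)$ containing $x$. An atom $(P,Q)$ is near $x$ if $P$ is. We use three facts.

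- **(N1)** There are $O(\kappa^d)$ cubes per level near $x$. Their parents are also near $x$.
- **(N2)** If $e\in E(x)$, then both ends of $e$, and all atoms with $H_{e\alpha}\ne0$, are near $x$. So is every atom whose support comes within distance $h_\alpha$ of $x$.
- **(N3)** If $\alpha$ is near $x$, so is every higher-level atom $\alpha'$ overlapping $\alpha$.

To check these, note that nearness follows from $|z_Q-x|_\infty\le(5\kappa-1)h_Q$ and implies $|z_Q-x|_\infty\le(5\kappa+1)h_Q$. This gives (N1). For (N2), let $h$ be the smaller side of the two ends. Both corners are within $(2\kappa+1)h$ of $x$. If $H_{e\alpha}\ne0$, then $h_\alpha\ge h$ and one of the corners lies in the support of $\psi_\alpha$. For (N3), $|z_{\alpha'}-x|_\infty\le(5\kappa+2)h_\alpha+h_{\alpha'}\le(2.5\kappa+2)h_{\alpha'}$.

## 3. A preconditioner for an arbitrary weight

Let $w:X\to(0,\infty)$ be any weight, with total mass $m$. Write $\int\varphi=\sum_xw(x)\varphi(x)$ and $w_\alpha=w\{x:\alpha\text{ is near }x\}$. For $c\in\mathbb R^A$ put
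$$g_i=\sum_{\ell(\alpha)=i}c_\alpha\nabla\psi_\alpha,\qquad G_j=\sum_{i\ge j}g_i,$$
$$S(x)^2=\sum_{\alpha\text{ near }x}c_\alpha^2,\qquad Z(x)=\max_{e\in E(x)}|(Hc)_e| .$$
There is a constant $C_1$ such that $\sum_i|g_i(x)|^2\le C_1S(x)^2$, where $|\cdot|$ is Euclidean length.

Let $D$ be any diagonal matrix with $2C_1w_\alpha\le D_\alpha\le4C_1w_\alpha$. By (N1),
$$\operatorname{tr}D\lesssim\kappa^dLm. \tag{2}$$
Let $M_{\alpha\alpha'}=\int\nabla\psi_\alpha\cdot\nabla\psi_{\alpha'}$ if $\ell(\alpha')>\ell(\alpha)$, and $M_{\alpha\alpha'}=0$ otherwise. Thus
$$(Mc)_\alpha=\int\nabla\psi_\alpha\cdot G_{\ell(\alpha)+1}.$$
The preconditioner is the triangular matrix $K=D+M$. We write $\|c\|_D^2=\sum D_\alpha c_\alpha^2$, and define $\|\cdot\|_{D^{-1}}$ likewise.

**Lemma 5.** Let $\sigma=\|Kc\|_{D^{-1}}$. Then:

- **(a)** $\frac12\|c\|_D^2+\int|G_0|^2+\|Mc\|_{D^{-1}}^2\le\sigma^2$.
- **(b)** $\int Z^2\lesssim L\sigma^2$.
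- **(c)** $w\{Z>t\}\lesssim\sigma^2(\log L)/t^2$ for every $t>0$.

*Proof.* (a) We have $\sigma^2=\|c\|_D^2+2\langle c,Mc\rangle+\|Mc\|^2_{D^{-1}}$. Also
$$\int|G_0|^2=\sum_i\int|g_i|^2+2\langle c,Mc\rangle\le\tfrac12\|c\|_D^2+2\langle c,Mc\rangle .$$
These give (a). In particular $\int S^2=\sum w_\alpha c_\alpha^2\lesssim\sigma^2$.

(b) Cauchy–Schwarz and the Lipschitz bound on $\nabla\psi_\alpha$ give, respectively,
$$|G_j(x)-G_{j'}(x)|\lesssim\sqrt{|j-j'|}\,S(x), \tag{3}$$
$$|G_j(x)-G_j(x')|\lesssim\sum_{i\ge j}2^{j-i}S(x)\lesssim S(x)\quad\text{if }|x-x'|_\infty\le2^j. \tag{4}$$

Let $e\in E(x)$ have ends $P\ni x$ and $Q$, and put $j=\ell(P)+\lceil\log_2(\kappa+1)\rceil$. Both ends have level at most $j$, and both corners are within $2^j$ of $x$.

For an atom of level $i\ge j$, Taylor's formula gives
$$H_{e\alpha}=\pm\frac{z_P-z_Q}{\operatorname{dist}(P,Q)}\cdot\nabla\psi_\alpha(x)+O(2^{j-i}),$$
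with the sign given by the orientation of $e$. The error is nonzero for only $O(1)$ atoms per level, all near $x$.

Only $O(\log\kappa)$ atoms of level below $j$ have $H_{e\alpha}\neq0$, and each has $|H_{e\alpha}|\lesssim1$. Indeed, if $\ell(\alpha)$ is at least the level of both ends, this follows from $|\nabla\psi_\alpha|\lesssim1$. Otherwise it follows from $|\psi_\alpha|\lesssim h_\alpha\le|h_P-h_Q|$. Hence
$$Z(x)\lesssim\max_j|G_j(x)|+\sqrt{\log L}\;S(x). \tag{5}$$
Since $G_L=0$, (3) gives $|G_j|\lesssim\sqrt L\,S$. This proves (b).

(c) Let $r=\lceil\log_2L\rceil$, and choose $\tau$ uniformly from $\{0,\dots,2^{L+r}-1\}^d$. A *$j$-cell* is the intersection of $X$ with a half-open cube of the grid $\tau+2^j\mathbb Z^d$. Call $\alpha$ *cut* if its support meets more than one $(\ell(\alpha)+r)$-cell. This has probability $O(1/L)$. Consider
$$\Sigma=\sum_{\alpha\text{ cut}}|c_\alpha|\int|\nabla\psi_\alpha|\,|G_{\ell(\alpha)+1}| .$$
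The same sum over all atoms is $O(L)\int S^2$. So we may fix $\tau$ with $\Sigma\lesssim\sigma^2$.

Call a $j$-cell *high* if $|G_j|>t$ throughout it. For each point lying in a high cell, select the high cell containing it with the largest $j$. Cells are nested, so distinct selected cells are disjoint.

Let $C$ be a selected $j$-cell, and put $j^-=\max(j-r,0)$. By (3),
$$t^2w(C)\lesssim\int_C|G_{j^-}|^2+r\int_CS^2 .$$
The identity $|G_0|^2=|G_{j^-}|^2+\sum_{i<j^-}(2g_i\cdot G_{i+1}+|g_i|^2)$ gives
$$\int_C|G_{j^-}|^2\le\int_C|G_0|^2+2\sum_{\ell(\alpha)<j^-}|c_\alpha|\,\Big|\int_C\nabla\psi_\alpha\cdot G_{\ell(\alpha)+1}\Big| .$$

If an atom in this sum is not cut, its support in $X$ lies inside $C$ or is disjoint from $C$. The last integral is then $(Mc)_\alpha$ or $0$, and the first case occurs for at most one selected cell. Summing over the selected cells and using (a),
$$t^2\sum_Cw(C)\lesssim\int|G_0|^2+\|c\|_D\|Mc\|_{D^{-1}}+\Sigma+r\int S^2\lesssim\sigma^2\log L .$$

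By (4), a point with $\max_j|G_j(x)|>2t$ either lies in a high cell or has $S(x)\gtrsim t$. Chebyshev's inequality for $S$, together with (5), gives (c). ∎

### Routing with the preconditioner

If $c=\partial_Au$, then $G_j=\nabla U_j$ by (1). The gradients of the $\chi_{Q'}$ on one level sum to zero. So for $\alpha=(P,Q)$,
$$(K\partial_Au)_\alpha=D_\alpha\,\partial_\alpha u+\sum_{Q'}\big(u(Q')-u(Q)\big)\int\nabla\psi_\alpha\cdot\nabla\chi_{Q'} . \tag{6}$$
Here $Q'$ ranges over the other cubes of level $\ell(Q)$ with $|z_{Q'}-z_Q|_\infty\le2h_Q$. All of them are adjacent to $Q$. Thus (6) defines a matrix $J$ with $K\partial_Au=J\partial u$. Row $\alpha$ of $J$ has $O(1)$ entries, each of size $O(D_\alpha)$.

The algorithm will know $M$ and $J$ only approximately. Throughout, $\eta=L^{-C}$ for a sufficiently large constant $C$. Let $\hat M,\hat J$ approximate each entry in row $\alpha$ of $M,J$ to within $O(\eta D_\alpha)$. We require $\hat M_{\alpha\alpha'}=0$ unless $\alpha'$ has higher level and overlaps $\alpha$. We require $\hat J$ to vanish outside the positions appearing in (6). Put
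$$\hat K=D+\hat M,\qquad Y=(\hat K^{-1})^{\mathsf T}H^{\mathsf T}.$$

By (N3), $|((\hat K-K)c)_\alpha|\lesssim\eta D_\alpha\sqrt L\,S(x)$ whenever $\alpha$ is near $x$. Square, average over such $x$, and sum over $\alpha$. This gives $\|(\hat K-K)c\|^2_{D^{-1}}\lesssim\eta^2\kappa^dL^2\int S^2$. By Lemma 5(a),
$$\|Kc\|_{D^{-1}}\le2\|\hat Kc\|_{D^{-1}}. \tag{7}$$

A *field* $F$ assigns to each $x\in X$ a flow $F(x)$ supported on $E(x)$. Then $\int F$ is a flow.

**Lemma 6.**

- **(a)** For every $y\in\mathbb R^A$, $\ \|J^{\mathsf T}y\|_1\lesssim\sum D_\alpha|y_\alpha|\le\sqrt{\operatorname{tr}D}\,\|y\|_D$.
- **(b)** For every flow $f$, $\ \|f-J^{\mathsf T}Yf\|_*\lesssim\eta L\sqrt{\operatorname{tr}D}\,\|Yf\|_D$.
- **(c)** If $\|F(x)\|_1\le b$ for all $x$, and $0<\delta<1$, then
$$\Big\|Y\!\int\! F\Big\|_D^2\lesssim\log L\,\Big(\log\frac1\delta\int\|F\|_1^2+\delta^2b^2m\Big).$$

*Proof.* Part (a) follows from the bound on the rows of $J$.

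For (b), let $u$ be 1-Lipschitz, $c=\partial_Au$ and $y=Yf$. Then $\langle f,\partial u\rangle=\langle y,\hat Kc\rangle$ and $\langle J^{\mathsf T}y,\partial u\rangle=\langle y,Kc\rangle$. Since $\|c\|_\infty\le1$, these differ by $O(\eta L)\sum D_\alpha|y_\alpha|$.

For (c), put $\varphi(x)=\|F(x)\|_1$. By duality there is $c$ with $\|\hat Kc\|_{D^{-1}}=1$ and
$$\Big\|Y\!\int\! F\Big\|_D=\Big\langle\int F,Hc\Big\rangle\le\int\varphi Z .$$
Integrating the tail bound of Lemma 5(c) and using (7), we get $\int_UZ\lesssim\sqrt{w(U)\log L}$ for every $U\subseteq X$. Therefore
$$\int\varphi Z\lesssim\sqrt{\log L}\int_0^b\sqrt{w\{\varphi>t\}}\;dt .$$
The range $t\le\delta b$ contributes at most $\delta b\sqrt m$ to the last integral. By Cauchy–Schwarz, the rest contributes at most $\big(\log(1/\delta)\int\varphi^2\big)^{1/2}$. ∎

## 4. Every flow dominates a nearly optimal flow

Let $\rho$ be a strictly positive measure on $X$, and let $f$ be a flow. Spread the cost of each edge over both of its ends in proportion to $\rho$:
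$$w_f(x)=\rho(x)\sum_{Q\ni x}\frac1{\rho(Q)}\sum_{e\text{ at }Q}|f_e|,\qquad w_f(X)=2\|f\|_1 .$$
Suppose $w\ge w_f$. The field
$$F^0(x)_e=\frac{f_e\,\rho(x)}{2w(x)}\sum_{\text{ends }Q\text{ of }e,\ Q\ni x}\frac1{\rho(Q)}$$
satisfies $\int F^0=f$ and $\|F^0(x)\|_1\le1$. Put $a=6/\varepsilon$.

**Lemma 7.** There is a field $F$ with $\|F(x)\|_1\le a$ for all $x$, such that
$$H^{\mathsf T}\!\int F=H^{\mathsf T}f\qquad\text{and}\qquad\int\|F\|_1\le(1+\varepsilon)^2\|f\|_* .$$

*Proof.* Minimize $\int\|F\|_1$ subject to the first two conditions. This linear program is feasible, because $F^0$ satisfies them. By duality its value is
$$\sup_c\ \Big[\langle f,\partial u_c\rangle-a\int(Z-1)_+\Big].$$

Fix $c$. Call a cube *good* if it contains a point with $Z(x)\le1+\varepsilon$. Good cubes are closed under taking ancestors, and $|\partial_eu_c|\le1+\varepsilon$ on every edge at a good cube. By Lemma 3, $u_c$ is $(1+\varepsilon)^2$-Lipschitz on the good cubes. Extend this restriction to a function $\bar u$ on $V$ with the same Lipschitz constant. Then $\langle f,\partial\bar u\rangle\le(1+\varepsilon)^2\|f\|_*$.

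If $\partial_e(u_c-\bar u)\ne0$, then some end $Q$ of $e$ is not good. Every $x\in Q$ has $Z(x)-1>\varepsilon$, so
$$|\partial_e(u_c-\bar u)|\le Z(x)+4\le a\,(Z(x)-1).$$
Average over $x\in Q$ with respect to $\rho$, multiply by $|f_e|$, and sum over such edges. This gives
$$\langle f,\partial(u_c-\bar u)\rangle\le a\sum_xw_f(x)(Z(x)-1)_+\le a\int(Z-1)_+ .$$
So the dual value is at most $(1+\varepsilon)^2\|f\|_*$. ∎

## 5. Approximating EMD in $\tilde O(\sqrt L)$ sampling rounds

Call $\rho$ *regular* if for all cubes $P,Q$,
$$\rho(P)\lesssim L\Big(\frac{h_P+\operatorname{dist}(P,Q)}{h_Q}\Big)^d\rho(Q). \tag{8}$$
Then adjacent cubes have masses within a factor $L^{O(1)}$. So do cubes of equal level that are near a common point.

In a **sampling algorithm**, every cube $Q$ holds a record of $L^{O(1)}$ numbers. Initially the record consists of $\rho(Q)$ and the values of an input flow on the edges at $Q$. In each round, every cube $Q$ does the following:

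1. It draws $\nu$ independent points of $Q$ with law $\rho(x)/\rho(Q)$.
2. It computes a new record from these points and the previous records of the cubes near them.

The output is read from the final record of the root $X$.

**Proposition 8.** Let $\rho$ be regular. Let $f$ be a flow with $\|f\|_1\lesssim\rho(X)$ and $|f_e|\le L^{O(1)}\rho(Q)$ for each end $Q$ of each edge $e$. There is a sampling algorithm with
$$R=O(\varepsilon^{-2-d/2}\sqrt L\log^{5/2}L)\ \text{ rounds},\qquad\nu=\exp(O(\log^2L)),$$
that outputs $(1\pm O(\varepsilon))\|f\|_*\pm O(L^{-5})\rho(X)$ with probability at least $0.99$.

The algorithm repeats the following phase.

**Lemma 9.** Suppose the records contain a regular $\rho$ and a flow $f$ with $|f_e|\le\Theta\rho(Q)$ at both ends of every edge, where $\Theta\ge1$. Put $m=2\|f\|_1+L^{-5}\rho(X)$. In $O(\varepsilon^{-2-d/2}\sqrt L\log^{3/2}L)$ rounds with $\nu=(\Theta L)^{O(1)}$, we can compute a flow $f'$ such that, with probability at least $1-1/L$,
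$$\|f'-f\|_*\le L^{-6}m,\qquad\|f'\|_1\le\|f\|_*+O(\varepsilon m),\qquad|f'_e|\le L^{O(1)}\Theta\rho(Q).$$

*Proof.* Take $w=w_f+L^{-5}\rho$, which has mass $m$. Call a function of $x$ *local* if it can be computed from the records of the cubes near $x$. Records keep all earlier results. Flow values are stored at both ends of an edge, and data for an atom $(P,Q)$ are stored at $P$.

The density $\theta=w/\rho$ is local. It lies in $[1/\Theta',\Theta']$ for some $\Theta'=L^{O(1)}\Theta$.

**Estimating integrals.** For local $\varphi$, a cube $Q$ estimates $\int_Q\varphi$ without bias by $\frac{\rho(Q)}\nu\sum_i\theta(x_i)\varphi(x_i)$. Each integral below is over a set $U$ that is a disjoint union of $L^{O(1)}$ cubes, all near the points of the cube that needs the result. One further round adds up the pieces. We use two bounds.

- **(E1)** If $|\varphi|\le b$, the error is at most $\eta b\,w(U)$, except with probability $L^{O(1)}\exp(-\nu\eta^2/2\Theta'^4)$. This is Hoeffding's inequality.
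- **(E2)** For any $\varphi$, the variance is at most $\Theta'^2\,w(U)\int\varphi^2/\nu$.

For a suitable $\nu=(\Theta L)^{O(1)}$, all $\Delta^{O(1)}$ uses of (E1) succeed together with probability at least $1-\eta$.

**Step 1: the preconditioner.** The number $w_\alpha$, and the integrals defining row $\alpha$ of $M$ and $J$, are integrals of explicit $O(1)$-bounded functions over $\{x:\alpha\text{ near }x\}$. By (E1) we obtain $D,\hat M,\hat J$ as required in Section 3.

The system $\hat Kc=v$ is solved from the top level down by
$$c_\alpha=\Big(v_\alpha-\sum_{\alpha'}\hat M_{\alpha\alpha'}c_{\alpha'}\Big)\Big/D_\alpha .$$
By (N2) and (N3), we obtain the following property.

> $(\ast)$ For $e\in E(x)$, the number $(H\hat K^{-1}v)_e$ depends only on the entries of $v$ and the rows of $\hat K$ indexed by atoms near $x$.

**Step 2: a convex program.** Let $p$ assign to each $x$ a probability vector $p(x)$ on $\{0\}\cup(E(x)\times\{+,-\})$. Define the field $F_p(x)_e=a(p_{e,+}(x)-p_{e,-}(x))$. With $\lambda=\kappa^dL/\varepsilon$, put
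$$y(p)=Y\Big(f-\int F_p\Big),\qquad\Psi(p)=a\int(1-p_0)+\lambda\|y(p)\|_D^2 .$$
The function $\Psi$ is convex. By Lemma 7, some $p^*$ has $\Psi(p^*)\le\|f\|_*+O(\varepsilon m)$.

We take gradients with respect to the pairing $\langle g,p\rangle_w=\int g\cdot p$. Coordinate $0$ of $\nabla\Psi(q)(x)$ is $-a$, and coordinate $(e,\pm)$ is
$$\mp2\lambda a\,\big(H\hat K^{-1}D\,y(q)\big)_e. \tag{9}$$

Put $\xi=L^{-d-5}m$. The second-order term of $\Psi$ is $\lambda\|Y\int(F_p-F_q)\|_D^2$. Apply Lemma 6(c) with $b=2a$ and $\delta$ a suitable negative power of $L$. For some $\beta=O(\lambda a^2\log^2L)$,
$$\Psi(p)\le\Psi(q)+\langle\nabla\Psi(q),p-q\rangle_w+\frac\beta2\int\|p-q\|_1^2+\xi. \tag{10}$$

**Step 3: estimating gradients.** Suppose $q$ is local. Let $\mathbf 1_\alpha$ denote a standard basis vector. Then
$$y(q)_\alpha=\int\big\langle F^0(x)-F_q(x),\,H\hat K^{-1}\mathbf 1_\alpha\big\rangle .$$
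By $(\ast)$, the integrand is local and vanishes unless $\alpha$ is near $x$. It is bounded by $(a+1)Z(x)$, where $Z$ is formed from $c=\hat K^{-1}\mathbf 1_\alpha$. By (7) and Lemma 5(b), the integral of its square is $O(a^2L/D_\alpha)$.

By (E2), the estimate $\hat y_\alpha$ has variance $O(\Theta'^2a^2L/\nu)$. By (2) and Markov's inequality, a suitable $\nu=(\Theta L)^{O(1)}$ ensures
$$\|\hat y-y(q)\|_D\le\eta\sqrt m\quad\text{with probability at least }1-\eta. \tag{11}$$

Replace $y(q)$ by $\hat y$ in (9). By $(\ast)$, this gives a local approximate gradient $g$. By (11) and Lemma 6(c), all $p,p'$ satisfy
$$|\langle g-\nabla\Psi(q),p-p'\rangle_w|\le2\lambda\eta\sqrt m\,\Big\|Y\!\int(F_p-F_{p'})\Big\|_D\le\xi. \tag{12}$$

**Step 4: accelerated descent.** We use the entropic accelerated method [Nes05, AT06], and include its analysis in order to track the errors. Start with $p^0(x)=v^0(x)$ uniform. For $t=1,\dots,T$, put $\tau_t=2/(t+1)$ and
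$$q^t=(1-\tau_t)p^{t-1}+\tau_tv^{t-1},$$
$$v^t(x)\propto v^{t-1}(x)\exp\!\big(-t\,g^t(x)/2\beta\big),$$
$$p^t=(1-\tau_t)p^{t-1}+\tau_tv^t,$$
where $g^t$ is the approximate gradient at $q^t$. By induction all iterates are local, so each iteration takes $O(1)$ rounds.

Let $\mathrm{KL}(p,v)=\int\sum_ip_i\log(p_i/v_i)$ and $W_t=t(t+1)/2$. Let $\Psi_t\le\Psi$ be the tangent affine function at $q^t$. We have $W_t\tau_t=t$ and $W_t\tau_t^2\le2$. So (10) and Pinsker's inequality give
$$W_t\Psi(p^t)\le W_{t-1}\Psi(p^{t-1})+t\,\Psi_t(v^t)+2\beta\,\mathrm{KL}(v^t,v^{t-1})+W_t\xi .$$
By (12), $\Psi_t(v^t)\le\Psi(p^*)+\langle g^t,v^t-p^*\rangle_w+\xi$. The update rule gives
$$t\langle g^t,v^t-p^*\rangle_w=2\beta\big[\mathrm{KL}(p^*,v^{t-1})-\mathrm{KL}(p^*,v^t)-\mathrm{KL}(v^t,v^{t-1})\big].$$
Sum over $t$ and use $\mathrm{KL}(p^*,v^0)\lesssim m\log L$. We get
$$\Psi(p^T)\le\Psi(p^*)+O\big(\beta m\log L/T^2\big)+2T\xi .$$

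Choose
$$T=\big\lceil\sqrt{\beta\log L/\varepsilon}\,\big\rceil=O(\varepsilon^{-2-d/2}\sqrt L\log^{3/2}L).$$
Then $T\xi\le\varepsilon m$, and so $\Psi(p^T)\le\|f\|_*+O(\varepsilon m)$.

**Step 5: the new flow.** Let $p=p^T$ and $y=y(p)$. Note that $\|y\|_D^2\le\Psi(p)/\lambda\lesssim m$. Consider
$$f^\circ=\int F_p+J^{\mathsf T}y .$$
Lemma 6(b) gives $\|f^\circ-f\|_*\le\eta L^{O(1)}m$. Lemma 6(a), the AM–GM inequality and (2) give
$$\|f^\circ\|_1\le a\int(1-p_0)+\lambda\|y\|_D^2+O(\operatorname{tr}D/\lambda)\le\|f\|_*+O(\varepsilon m).$$

We compute an approximation $f'$ to $f^\circ$ as follows. Estimate each $(\int F_p)_e$ by (E1), integrating over the union of the ends of $e$. Estimate $y$ as in (11), and clip each coordinate to $[-L^7,L^7]$ to get $\bar y$. Use $\hat J^{\mathsf T}\bar y$ in place of $J^{\mathsf T}y$.

Since $|\bar y_\alpha-y_\alpha|\le|\hat y_\alpha-y_\alpha|+L^{-7}y_\alpha^2$, we have
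$$\|f'-f^\circ\|_1\le\eta L^{O(1)}m+O(L^{-7}m).$$
This proves the first two claims. For an edge $e=(P,Q)$, regularity gives
$$|f'_e|\lesssim a\,w(P\cup Q)+L^7\sum_{\alpha:\ \hat J_{\alpha e}\neq0}D_\alpha\le L^{O(1)}\Theta\min(\rho(P),\rho(Q)).$$
The total failure probability is $O(T\eta)\le1/L$. ∎

*Proof of Proposition 8.* Apply Lemma 9 for $\lceil5\log_2L\rceil$ phases, obtaining flows $f=f_0,f_1,\dots$. The parameter $\Theta$ stays below $\exp(O(\log^2L))$, which gives the bound on $\nu$. We have
$$\|f_{i+1}\|_1\le\|f_i\|_*+O(\varepsilon)\|f_i\|_1+O(L^{-5})\rho(X),$$
where the coefficient $O(\varepsilon)$ is at most $1/2$. By induction, $\|f_i\|_1\lesssim\rho(X)$ and $\|f_i-f\|_*\lesssim iL^{-6}\rho(X)$.

Solving the recurrence, the last flow has cost at most $(1+O(\varepsilon))\|f\|_*+O(L^{-5})\rho(X)$. Its cost is also at least $\|f\|_*-O(L^{-5})\rho(X)$. For this flow the cost equals $\int w_f/2w$, which the root estimates by (E1) in one more round. ∎

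## 6. From sampling rounds to linear sketches

If $\mu=0$, all measurements vanish and we output $0$. Assume $\mu\neq0$.

### 6.1 Linear data for each cube

With $f^0$ from Lemma 4, define
$$\omega(Q,\alpha)=\sum_{x\in Q}(1+|x-z_\alpha|_\infty)^{-d},\qquad\rho_0(Q)=\sum_\alpha\omega(Q,\alpha)\,|f^0_\alpha| .$$
This is a strictly positive measure. We have
$$\Big(\frac{h_Q}{h_Q+|z_Q-z_\alpha|_\infty}\Big)^d\le\omega(Q,\alpha)\lesssim L\Big(\frac{h_Q}{h_Q+|z_Q-z_\alpha|_\infty}\Big)^d .$$
For the upper bound, compare term by term if $|z_Q-z_\alpha|_\infty\ge2h_Q$, and use $\omega(X,\alpha)\lesssim L$ otherwise.

Since $h_Q+|z_Q-z_\alpha|_\infty\le h_P+|z_P-z_\alpha|_\infty+\operatorname{dist}(P,Q)$, the measure $\rho_0$ is regular. Also $|f^0_\alpha|\le\rho_0(P)$ for $\alpha=(P,Q)$, and
$$\|f^0\|_1\le\rho_0(X)\lesssim L^2\,\mathrm{EMD}(\mu).$$

We use the standard $\ell_1$ sketch [Ind06, KNW10]. It is a matrix $\mathcal C$ with $L^{O(1)}$ independent rows, each having $L^{O(1)}$-wise independent standard Cauchy entries. For any fixed $v$, the median of the numbers $|(\mathcal Cv)_i|$ is $(1\pm1/L)\|v\|_1$, except with probability $\Delta^{-2d}$.

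For each cube $Q$, let the vector $b(Q)$ consist of:

- the values $f^0_\alpha$ for the atoms stored at $Q$;
- the vector $\mathcal Cv$, where $v_\alpha=\omega(Q,\alpha)f^0_\alpha$.

These are $L^{O(1)}$ linear functions of $\mu$. Let $\tilde\rho(Q)$ be the median estimate obtained from $b(Q)$. With probability at least $0.99$, we have $\tilde\rho(Q)=(1\pm1/L)\rho_0(Q)$ for every $Q$, and
$$\sum_Q\|b(Q)\|_1\le L^{O(1)}\rho_0(X). \tag{13}$$
For (13), note that all entries of $\mathcal C$ are at most $\Delta^{O(1)}$ in absolute value with high probability. Entries truncated at this size have mean absolute value $O(L)$. Now apply Markov's inequality and $\sum_Q\rho_0(Q)=(L+1)\rho_0(X)$. Fix such a $\mathcal C$.

Next we round the data randomly, so that small decoding errors will have no effect. With independent uniform offsets $o_Q,o_\alpha\in[0,1]$, put
$$\bar\rho(Q)=\exp\Big(\frac{\lfloor L\ln\tilde\rho(Q)+o_Q\rfloor}L\Big),\qquad\bar f_\alpha=\frac{\bar\rho(P)}{L^6}\Big\lfloor\frac{L^6f^0_\alpha}{\bar\rho(P)}+o_\alpha\Big\rfloor, \tag{14}$$
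where $\alpha$ is stored at $P$.

Define a measure $\rho$ by setting $\rho(X)=\bar\rho(X)$ and splitting the mass of each cube among its children in proportion to $\bar\rho$. The ratio $\rho/\rho_0$ changes by a factor $e^{\pm O(1/L)}$ per level. So $\rho$ is within a constant factor of $\rho_0$, and is regular. Moreover $\|\bar f-f^0\|_1\lesssim L^{-5}\rho(X)$.

Proposition 8 therefore applies to $(\rho,\bar f)$ for every choice of offsets. Its output is $(1\pm O(\varepsilon))\mathrm{EMD}(\mu)$ with probability at least $0.99$. It remains to compute this output in small space.

### 6.2 Lazy evaluation and the proof of Theorem 2

Let $\mathcal N_R=\{X\}$. Let $\mathcal N_{t-1}$ be the set of cubes near a point drawn in round $t$ by a cube of $\mathcal N_t$. After round $t$, only the records of cubes in $\mathcal N_t$ are needed.

By (N1), each $\mathcal N_t$ is closed under taking ancestors. Also $\mathcal N_t\subseteq\mathcal N_{t-1}$, and
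$$|\mathcal N_0|\le(\nu L^{O(1)})^R=\exp(O(R\log^2L)).$$

For Theorem 2, draw each point by descending one level at a time, and use one pass for each level $j=L,\dots,0$. In the pass for level $j$, store $b(Q)$ for all children of the level-$(j+1)$ cubes of $\mathcal N_0$. In the first pass, store $b(X)$.

This lets every pending draw descend to level $j$. It then determines the level-$j$ members of $\mathcal N_R,\dots,\mathcal N_0$, in that order. Draws made by lower cubes add no further members at level $j$, because the sets are closed under ancestors.

After the last pass we know all the required points and initial records. The number of stored values is $\exp(O(R\log^2L))$. Bit precision is discussed at the end of Section 6.3. ∎

### 6.3 One pass: the proof of Theorem 1

We show that $\exp(O(\sqrt{RL}\log L))$ measurements suffice. With the value of $R$ from Proposition 8, this is the stated bound. If $R\log^2L>L$, it allows us to store $\mu$. So assume $R\log^2L\le L$, and put
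$$s=\big\lceil\sqrt{L/R}\,\log L\big\rceil\ge\log^2L .$$
A *checkpoint* is a cube whose level is a multiple of $s$.

**Drawing points.** For every round $t$, sample index $i$, cube $Q$ and checkpoint $C\subsetneq Q$, take an independent rate-one exponential variable $\zeta_{t,i,Q,C}$.

To draw sample $i$ of $Q$ in round $t$, start at $Q$. From the current cube $P$, move to the subcube $C$ on the next lower checkpoint level that minimizes $\zeta_{t,i,Q,C}/\rho(C)$. This selects $C$ with probability $\rho(C)/\rho(P)$. So the final point has the required law.

Call the lazy evaluation with these draws and the exact data (14) the *ideal run*. It reads only cubes lying at most $s$ levels below a member of $\mathcal N_0$. This includes the cubes needed to compute $\rho$ from $\bar\rho$. The numbers of cubes read and of exponentials inspected are both at most
$$N=\exp(O(R\log^2L+s))\le\Delta^{O(1)} .$$

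In each step of a draw, the minimum is exponential with rate $\rho(P)$. So with probability at least $0.99$, every step $P\to C$ of the ideal run has $\zeta_{t,i,Q,C}\le\ln(100N)\,\rho(C)/\rho(P)$. Define
$$B_{t,i,Q,C}=\min\big\{\Delta^{d+1},\ \ln(100N)/\zeta_{t,i,Q,C}\big\}.$$
Then $\mathbb E B_{t,i,Q,C}\lesssim L^2$. By (8), $\rho(P)/\rho(C)\le\Delta^{d+1}$. So on the event above, every step taken satisfies
$$B_{t,i,Q,C}\ge\rho(P)/\rho(C). \tag{15}$$

**Multipliers that do not depend on the input.** Let $\Gamma=2^{ds}L^{O(1)}$, with a sufficiently large exponent. Let $\Lambda_R$ be the indicator of the root, and define
$$\Lambda_{t-1}(Q')=\Gamma\sum_P\ \sum_{Q\supseteq P}\ \sum_{i=1}^{\nu}\ \Lambda_t(Q)\prod_{\substack{C\text{ checkpoint}\\P\subseteq C\subsetneq Q}}B_{t,i,Q,C}.$$
Here $P$ ranges over the cubes of level $\ell(Q')$ with $|z_P-z_{Q'}|_\infty\le5\kappa h_P$. Finally put
$$\Lambda(Q)=\Gamma\sum_{P\supseteq Q}\Lambda_0(P).$$

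**Lemma 10.**

- **(a)** For every cube $Q$, $\ \mathbb E\Lambda(Q)\le\bar\Lambda:=\exp(O(\sqrt{RL}\log L))$.
- **(b)** If (15) holds, every cube $Q$ read by the ideal run satisfies $\Lambda(Q)\rho(Q)\ge\rho(X)$.

*Proof.* (a) Expand the recursion. It has at most $(\nu L^{O(1)})^{R+1}$ terms, each equal to $\Gamma^{R+1}$ times a product of variables $B$. Within one term, the level intervals $[\ell(P),\ell(Q))$ of different rounds are disjoint. So the product has at most $L/s+1$ factors in total, and they are independent. Hence
$$\log\mathbb E\Lambda(Q)\lesssim R(\log^2L+s)+(L/s+1)\log L\lesssim\sqrt{RL}\log L .$$

(b) We show by downward induction on $t$ that $\Lambda_t(Q)\rho(Q)\ge\rho(X)$ for $Q\in\mathcal N_t$. This is clear for $t=R$. Let $Q'$ be near a point $x$ drawn by $Q\in\mathcal N_t$ in round $t$. Let $P\ni x$ have the level of $Q'$.

If $P\supsetneq Q$, then $P\in\mathcal N_t$. The term with $P$ in place of $Q$ has an empty product and gives $\Lambda_{t-1}(Q')\ge\Gamma\rho(X)/\rho(P)$. This suffices by (8).

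If $P\subseteq Q$, let $C^*$ be the last cube visited by the draw that contains $P$. By (15), the product for this draw is at least $\rho(Q)/\rho(C^*)$. So $\Lambda_{t-1}(Q')\ge\Gamma\rho(X)/\rho(C^*)$. Since $P$ is at most $s$ levels below $C^*$, (8) gives $\rho(C^*)\le\Gamma\rho(Q')$. This completes the induction.

Finally, a cube $Q$ that is read lies at most $s$ levels below some $P\in\mathcal N_0$. Then $\rho(P)\le\Gamma\rho(Q)$, and (b) follows. ∎

**The sketch.** We use the standard point-query sketch [CCF02, CM05]. For $v\in\mathbb R^{n'}$, it takes $O(k'\log n')$ linear measurements, defined by pairwise independent hash functions. With probability at least $0.99$, it estimates every coordinate of $v$ to within $\|v\|_1/k'$.

Our sketch is the point-query sketch of the vector
$$\big(\Lambda(Q)\,b(Q)\big)_{Q\in V},$$
which is linear in $\mu$. By (13), Lemma 10(a) and Markov's inequality, this vector has $\ell_1$ norm at most $\bar\Lambda L^{O(1)}\rho(X)$ with probability at least $0.99$.

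Let $\gamma=1/(NL^{C'})$ for a large constant $C'$, and take $k'=\bar\Lambda L^{O(1)}/\gamma$. The number of measurements is $\exp(O(\sqrt{RL}\log L))$. By Lemma 10(b), dividing the estimates by $\Lambda(Q)$ recovers each entry of $b(Q)$ to within $\gamma\rho(Q)$, for every cube read by the ideal run.

**Decoding.** The decoder performs the lazy evaluation with these estimates in place of $b(Q)$. We claim that it reproduces the ideal run exactly, with high probability.

Condition on $\mathcal C$ and the exponentials. When the ideal run first reads a cube, the offsets of that cube are independent of everything it has read so far. So each argument of a floor in (14) lies within $\gamma L^7$ of an integer with probability at most $2\gamma L^7$. With probability at least $0.99$, this happens for none of the $O(N)$ floors evaluated.

Perturbing the entries of $b(Q)$ by $\gamma\rho(Q)$ moves the median $\tilde\rho(Q)$ by at most $\gamma\rho(Q)$. So the argument of the first floor in (14) moves by $O(\gamma L)$, and $\bar\rho(Q)$ is unchanged. The argument of the second floor then moves by $O(\gamma L^6)$, and $\bar f_\alpha$ is unchanged. By induction over the reads, the two runs coincide.

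The failure probabilities add up to less than $0.1$.

**Randomness and precision.** The ideal run inspects at most $N$ exponentials, and the proof of Lemma 10(a) multiplies at most $L+1$ of them. So it suffices that they be $(N+L+1)$-wise independent. The matrix $\mathcal C$ and the hash functions need seeds of $L^{O(1)}$ bits. The offsets are drawn during decoding.

We discretize the random variables and the sketch matrix to $L^{O(1)}$ bits. This is harmless. All accuracies required above are at least $\Delta^{-O(1)}\mathrm{EMD}(\mu)$, and $\|\mu\|_1\le2\,\mathrm{EMD}(\mu)$. The discretization changes the outcome of some draw with negligible probability.

Each counter then takes $L^{O(1)}+O(\log n)$ bits. A column of the sketch matrix can be generated from the seeds within the space bound, by looping over the cubes. This proves Theorem 1. ∎

## References

- [ADIW09] A. Andoni, K. Do Ba, P. Indyk, D. Woodruff. Efficient sketches for Earth-Mover Distance, with applications. FOCS 2009.
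- [AF84] E. Acerbi, N. Fusco. Semicontinuity problems in the calculus of variations. Arch. Rational Mech. Anal., 1984.
- [AKO11] A. Andoni, R. Krauthgamer, K. Onak. Streaming algorithms via precision sampling. FOCS 2011.
- [AKR15] A. Andoni, R. Krauthgamer, I. Razenshteyn. Sketching and embedding are equivalent for norms. STOC 2015.
- [And17] A. Andoni. High frequency moments via max-stability. ICASSP 2017.
- [ANOY14] A. Andoni, A. Nikolov, K. Onak, G. Yaroslavtsev. Parallel algorithms for geometric graph problems. STOC 2014.
- [AT06] A. Auslender, M. Teboulle. Interior gradient and proximal methods for convex and conic optimization. SIAM J. Optim., 2006.
- [CCF02] M. Charikar, K. Chen, M. Farach-Colton. Finding frequent items in data streams. ICALP 2002.
- [Cha02] M. Charikar. Similarity estimation techniques from rounding algorithms. STOC 2002.
- [CM05] G. Cormode, S. Muthukrishnan. An improved data stream summary: the count-min sketch and its applications. J. Algorithms, 2005.
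- [GO26] C. Gartland, M. Ostrovskii. Lower estimates for $L_1$-distortion of transportation cost spaces. arXiv:2602.14852.
- [GORY26] C. Gartland, M. Ostrovskii, Y. Rabani, R. Young. $L_1$-distortion of Earth Mover Distances and transportation cost spaces on high dimensional grids. arXiv:2602.19434.
- [Ind04] P. Indyk. Algorithms for dynamic geometric problems over data streams. STOC 2004.
- [Ind06] P. Indyk. Stable distributions, pseudorandom generators, embeddings, and data stream computation. J. ACM, 2006.
- [IT03] P. Indyk, N. Thaper. Fast image retrieval via embeddings. Workshop on Statistical and Computational Theories of Vision, 2003.
- [KNP19] A. Khesin, A. Nikolov, D. Paramonov. Preconditioning for the geometric transportation problem. SoCG 2019.
- [KNW10] D. Kane, J. Nelson, D. Woodruff. On the exact space complexity of sketching and streaming small norms. SODA 2010.
- [McG06] A. McGregor (ed.). Open problems in data streams and related topics. IITK Workshop on Algorithms for Data Streams, 2006.
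- [Nes05] Yu. Nesterov. Smooth minimization of non-smooth functions. Math. Program., 2005.
- [NS07] A. Naor, G. Schechtman. Planar earthmover is not in $L_1$. SIAM J. Comput., 2007.
- [PR07] M. Parnas, D. Ron. Approximating the minimum vertex cover in sublinear time and a connection to distributed algorithms. Theoret. Comput. Sci., 2007.
- [She17] J. Sherman. Generalized preconditioning and undirected minimum-cost flow. SODA 2017.
- [XZ02] J. Xu, L. Zikatanov. The method of alternating projections and the method of subspace corrections in Hilbert space. J. Amer. Math. Soc., 2002.
- [ZJ25] J. Zhang, P. Jaillet. Efficient online mirror descent stochastic approximation for multi-stage stochastic programming. arXiv:2506.15392.
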